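# A Quasi-Polynomial Algorithm for ARRIVAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ARRIVAL problem asks which terminal a train reaches in a directed graph whose vertices serve their outgoing edges in round-robin order. The problem lies in NP ∩ coNP, and the best previous time bound known to us for graphs with $n$ vertices is $2^{O(\sqrt n\log n)}$. We give a deterministic algorithm that runs in time $2^{O(\log^2 n)}$ and polynomial space. A round-robin switch is a fair environment, and we borrow from synthesis the idea of replacing such an environment by a random one. The resulting Markov chain does not predict the terminal, but it shows where to cut the graph. The algorithm has two steps. First, one binary search finds the approximate number of departures from more than half of the vertices at once. Second, polynomially many corrections make these numbers exact on a set whose removal leaves only components of at most half the size.

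## 1 Introduction

Round-robin scheduling is the simplest way to resolve choices fairly. A system that is scheduled in this way has a single execution, but the execution can take exponentially many steps to reach its outcome. Dohrau, Gärtner, Kohler, Matoušek, and Welzl [4] isolated the question of predicting the outcome. A train moves through a directed graph in which every vertex alternates between its two outgoing edges. The problem ARRIVAL asks whether the train reaches a given destination.

ARRIVAL lies in NP ∩ coNP [4], and even in UP ∩ coUP [8], but it is not known to lie in P. It shares this status with parity, mean-payoff, and simple stochastic games. Parity games can be solved in quasi-polynomial time [2], and recent preprints give such bounds for the other two [12, 13]. We know of no reduction from ARRIVAL to these games. The best bound known to us for ARRIVAL is $2^{O(\sqrt n\log n)}$, due to Gärtner, Haslebacher, and Hoang [9]. Haslebacher [10] obtained $2^{O(k\log^2 n)}$ for graphs of treewidth $k$. We show that quasi-polynomial time suffices for all graphs.

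Our starting point is an idea of Chatterjee, Henzinger, and Jobstmann [3]. To solve a game whose environment must treat certain edges fairly, they let a coin choose these edges and solve the resulting probabilistic game. Their argument needs only that both environments take each edge infinitely often. A switch resembles a coin more closely than that: the number of times it takes an edge always differs from the coin's expectation by less than one. We use this stronger resemblance to obtain quantitative information about the run.

**Example.** Consider vertices $v_1,\dots,v_k,u_1,\dots,u_k$ and two terminals, *yes* and *no*. The first edge of $v_i$ leads to $v_1$ and the second to $v_{i+1}$, where $v_{k+1}=u_1$. The first edge of $u_i$ leads to $u_{i+1}$ and the second to *no*, where $u_{k+1}$ is *yes*. A train that starts at $v_1$ departs from $v_i$ exactly $2^{k-i+1}$ times, and then travels straight to *yes*. If coins replace the switches, it reaches *yes* with probability only $2^{-k}$. So the coins are useless for predicting the terminal. However, they give $2^{k-i+1}$ as the expected number of departures from $v_i$. This example suggests that the coins describe the proportions of the traffic inside a busy part of the graph, and that exact computation is needed where the traffic leaves that part.

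**Contributions.** We give a deterministic algorithm for ARRIVAL with running time $2^{O(\log^2 n)}$ and polynomial space. The algorithm also handles arbitrary out-degrees and numbers of trains given in binary. For $n$ switches and $m$ edges, its running time is $m^{O(\log n)}$ times a polynomial in the input length. Within the same bound we compute the exact length of the run.

The Markov chain assigns a weight to every vertex. From the weights we obtain a strongly connected *core* that contains more than half of the vertices. The departure counts on the core are determined, up to a controlled error, by a single number. First, we find this number by binary search, solving only the graph outside the core. Second, we correct the counts on the *boundary* of the core, where only polynomially many values remain possible for each vertex. Both steps make polynomially many recursive calls on at most half of the vertices.

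We do not settle whether ARRIVAL lies in P.

**Related works.** Switching flows, which certify the outcome of a run, come from [4]. The work of [9] guesses the numbers of departures from a set of vertices and corrects the guess by a monotone fixed-point computation. The work of [10] uses binary search, one vertex at a time, and recurses along small balanced separators. We reuse all of these ideas. In both algorithms the size of the guessed set enters the exponent. Our approach differs in that the set may be large, because one binary search positions all of its vertices. A polynomial-time algorithm for tree-like multigraphs appears in [1], and switching games with players are studied in [5].

Holroyd and Propp [11] bound the difference between round-robin walks and Markov chains. Friedrich and Levine [7] speed up the simulation of growth models by starting from approximate departure counts and correcting them. The nested strongly connected sets from which we choose the core are familiar from hierarchical clustering [14] and from the theory of metastability [6]. Our proofs do not depend on results from these works.

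**Outline.** Section 2 defines switch graphs, flows, and the associated Markov chain. Section 3 discusses assumptions on departure counts and what makes them useful. Sections 4 and 5 compute coarse and exact assumptions, and Section 6 combines the two steps.

## 2 Preliminaries

**Switch Graphs.** A *switch graph* is a finite directed multigraph whose vertices are divided into *switches* and *terminals*. A terminal has no outgoing edges. A switch $v$ has an ordered list of $d_v\ge1$ outgoing edges. Loops and parallel edges are allowed, and every edge is listed explicitly. We write $n$ for the number of switches and $m$ for the number of edges, so $n\le m$. The graph is *terminating* if every switch has a path to a terminal.

A *component* of a set $W$ of switches is a strongly connected component of the subgraph induced by $W$. Single vertices count as strongly connected. For a vector $z$ and a set $A$, we write $z(A)=\sum_{v\in A}z_v$ and $\|z\|=\sum_v|z_v|$. Vectors are compared coordinatewise.

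**Runs.** Initially, $b_v\ge0$ trains stand at each switch $v$. A step picks a train at a switch and moves it along the next edge in the cyclic list of that switch, beginning with the first edge. A *run* continues until all trains are at terminals.

Every run is strongly fair: a switch that is used infinitely often uses each of its edges infinitely often. In an infinite run, the switches that are used infinitely often therefore form a nonempty set that no edge leaves. Hence all runs in a terminating graph are finite.

In ARRIVAL there is one train, all out-degrees are two, and one vertex is the destination. We turn the destination, and every vertex with no path to it, into a terminal. This preserves the answer and makes the graph terminating. From now on we fix a terminating switch graph.

**Switching Flows.** Let $e$ be the $i$-th edge of a switch $v$. For every integer $k$, put
$$\varphi_e(k)=\left\lceil\frac{k-i+1}{d_v}\right\rceil .$$
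For $k\ge0$, this is the number of times $e$ is taken in the first $k$ departures from $v$. The following properties hold for all integers $k$.

- **(F1)** $\varphi_e$ is nondecreasing.
- **(F2)** The values $\varphi_e(k)$, over the edges $e$ of $v$, sum to $k$.
- **(F3)** $|\varphi_e(k)-k/d_v|<1$.

For (F2), note that all values vanish at $k=0$, and that exactly one of them grows by one when $k$ does.

An *instance* $(U,b)$ consists of a set $U$ of switches and a *supply* $b\in\mathbb Z^U$. For $A\subseteq U$, let $\mathrm{In}(A)$ be the set of edges from $U\setminus A$ to $A$. Let $\mathrm{Out}(A)$ be the set of edges from $A$ to any vertex outside $A$, whether in $U$ or not. As the graph is terminating, $\mathrm{Out}(A)\neq\emptyset$ for every nonempty $A$.

For $x\in\mathbb Z^U$ and an edge $e$ with source $u\in U$, we write $\varphi_e(x)$ for $\varphi_e(x_u)$. The *surplus* of $x$ at $v\in U$ is
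$$s_x(v)=b_v-x_v+\sum_{e\text{ from }U\text{ to }v}\varphi_e(x).$$
By (F2), every $A\subseteq U$ satisfies
$$s_x(A)=b(A)+\sum_{e\in\mathrm{In}(A)}\varphi_e(x)-\sum_{e\in\mathrm{Out}(A)}\varphi_e(x).\tag{1}$$
The vector $x$ is a *switching flow* of $(U,b)$ if all surpluses are zero.

The departure counts of a run form a switching flow on the set of all switches. There may be other switching flows, but they all give the same outcome [4, 9]. We include a proof, since we allow negative entries.

**Theorem 1 (Switching flows).** *Let $x$ and $y$ be switching flows of $(U,b)$ and $(U,c)$, where $b\le c$. Then $\varphi_e(x)\le\varphi_e(y)$ for all $e\in\mathrm{Out}(U)$. In particular, all switching flows of an instance agree on the edges in $\mathrm{Out}(U)$.*

*Proof.* Let $A=\{v\in U\mid x_v>y_v\}$. By (1) and (F1),
$$\sum_{e\in\mathrm{Out}(A)}\bigl(\varphi_e(x)-\varphi_e(y)\bigr)=b(A)-c(A)+\sum_{e\in\mathrm{In}(A)}\bigl(\varphi_e(x)-\varphi_e(y)\bigr)\le0 .$$
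Every term on the left is nonnegative, and hence zero. This proves the claim for edges with source in $A$. For the other edges it follows from (F1). ∎

Thus it suffices to compute any switching flow.

**Probabilistic Graphs.** Following [3], we replace every switch by a state that picks one of its edges uniformly at random. Fix an instance $(U,b)$. From every switch, some simple path leaves $U$. The random walk follows this path with probability at least $\prod_v 1/d_v\ge2^{-m}$. So the walk leaves $U$ after at most $n2^m$ steps in expectation.

Let $\Gamma(u,v)$ be the expected number of visits to $v$ before the walk from $u$ leaves $U$. For each $c\in\mathbb R^U$, the linear system
$$d_vz_v=c_v+\sum_{\text{edges }u\to v,\ u\in U}z_u\qquad(v\in U)$$
has the unique solution $z_v=\frac1{d_v}\sum_u c_u\Gamma(u,v)$.

We denote the solution for $c=b$ by $h$, and the solution for $c=d=(d_v)_{v\in U}$ by $g$. We call $g_v$ the *weight* of $v$. Both vectors are rational and computable in polynomial time, and
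$$1\le g_v\le mn2^m,\qquad |h_v|\le\|b\|\,n2^m .$$
We write $g_e$ and $h_e$ for the entries at the source of an edge $e$. Summing the equations over $A\subseteq U$ gives
$$\sum_{e\in\mathrm{Out}(A)}h_e-\sum_{e\in\mathrm{In}(A)}h_e=b(A),\qquad
\sum_{e\in\mathrm{Out}(A)}g_e-\sum_{e\in\mathrm{In}(A)}g_e=d(A).\tag{2}$$

## 3 Assumptions

In this section we explain how an assumption on some switches reduces an instance to smaller ones, and which sets of switches are suitable. Throughout Sections 3 to 5, we fix an instance $(U,b)$ with $U\ne\emptyset$.

An *assumption* is a pair $(F,p)$ with $F\subseteq U$ and $p\in\mathbb Z^F$. It prescribes $p_v$ departures from each $v\in F$, regardless of how many trains arrive there. A *completion* of $(F,p)$ is a vector $x\in\mathbb Z^U$ that equals $p$ on $F$ and has zero surplus on $U\setminus F$. Equivalently, its restriction to $U\setminus F$ is a switching flow for the supply $b$ plus the flow sent by $F$.

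The *total surplus* of a completion $x$ is $N(x)=s_x(U)=s_x(F)$. The assumption is *exact* if its completions are switching flows.

**Lemma 2.** *Let $x$ and $y$ be completions of $(F,p)$ and $(F,q)$, where $p\le q$. Then*

1. *$N(x)\ge N(y)$, and*
2. *$s_x(v)+p_v\le s_y(v)+q_v$ for all $v\in F$.*

*Proof.* By (F1), we have $\varphi_e(x)\le\varphi_e(y)$ for all edges with source in $F$. Theorem 1, applied to $U\setminus F$, extends this inequality to all edges that leave $U\setminus F$. The inequality thus holds on $\mathrm{Out}(U)$, which gives the first claim by (1). It also holds on all edges from $U$ to $F$, which gives the second. ∎

Taking $p=q$ shows that the surpluses do not depend on the choice of completion.

For a recursive algorithm, completions must be cheaper than the original instance. We therefore require the following condition on $F$.

- *Splitting:* every component of $U\setminus F$ has at most $|U|/2$ switches.

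If $F$ is splitting, we compute a completion by solving the components of $U\setminus F$ in topological order. The supply of a component is $b$ plus the flow from $F$ and from earlier components. This takes at most $n$ recursive calls, each on at most $|U|/2$ switches.

The next example shows why this condition is not enough.

**Example.** Suppose that a completion of $(F,p)$ has positive total surplus. By Lemma 2, every switching flow exceeds $p$ at some switch of $F$. If $F=\{v\}$, this tells us to increase $p_v$, so we can use binary search. If $F$ is large, we do not learn which entry to increase. Nesting one binary search per switch puts $|F|$ in the exponent, and a graph need not have a small splitting set.

We therefore look for a splitting set whose departure counts rise and fall together. The probabilistic graph provides one.

## 4 Coarse Assumptions

### 4.1 Levels in Probabilistic Graphs

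The *level* of a switch $v$ in a vector $x\in\mathbb Z^U$ is
$$t_v=\frac{x_v/d_v-h_v}{g_v}.$$
It measures the deviation of $x_v$ from the prediction of the coins, in units of the weight of $v$. It is strictly increasing in $x_v$. We write $t_e$ for the level of the source of $e$.

The following lemma says that the level cannot change much along an edge of large weight, unless a surplus accounts for the change. It is the only place where we compare switches with coins.

**Lemma 3.** *Let $x\in\mathbb Z^U$ and $\theta\in\mathbb R$.*

1. *If $A=\{v\in U\mid t_v>\theta\}$, then every $e\in\mathrm{Out}(A)$ satisfies*
$$0<(t_e-\theta)\,g_e\le m-\theta\,d(A)-s_x(A).$$
2. *If $A=\{v\in U\mid t_v<\theta\}$, then every $e\in\mathrm{Out}(A)$ satisfies*
$$0<(\theta-t_e)\,g_e\le m+\theta\,d(A)+s_x(A).$$

*Proof.* By (F3), the value $\varphi_e(x)$ differs from $h_e+t_eg_e$ by less than one. Substitute this into (1) and apply both identities of (2). For every $A\subseteq U$ we obtain
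$$s_x(A)=\sum_{e\in\mathrm{In}(A)}(t_e-\theta)g_e-\sum_{e\in\mathrm{Out}(A)}(t_e-\theta)g_e-\theta\,d(A)+\eta,$$
where $|\eta|\le m$.

In the first case, the terms of the first sum are nonpositive and those of the second sum are positive. In the second case, the terms of the first sum are nonnegative and those of the second sum are negative. In both cases the claim follows by keeping only the term of the given edge. ∎

**Corollary 4.** *In a switching flow $x$, all levels lie in $[-m,m]$. Hence $\|x\|\le(\|b\|+1)\,2^{O(m)}$.*

*Proof.* If $A=\{v\mid t_v>m\}$ is nonempty, then Lemma 3(1) gives $0<m-m\,d(A)\le0$, which is impossible. The lower bound follows in the same way from Lemma 3(2). The bound on $\|x\|$ follows from $x_v=d_v(h_v+t_vg_v)$. ∎

### 4.2 Computing Coarse Assumptions

If the empty set is splitting, then the completion of the empty assumption solves the instance. So suppose that $U$ has a component with more than $|U|/2$ switches.

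For a real number $\tau$, let $U_\tau=\{v\in U\mid g_v\ge\tau\}$. We choose $\tau$ as the largest weight for which $U_\tau$ has a component with more than $|U|/2$ switches. We call this component the *core* and denote it by $C$. Both $\tau$ and $C$ can be found in polynomial time by trying all weights. We have $\tau\ge1$, and $C$ is splitting because $|U\setminus C|<|U|/2$.

For every integer $i$, the *coarse assumption* $(C,p^i)$ is given by
$$p^i_v=\Bigl\lfloor d_v\Bigl(h_v+\frac i\tau\,g_v\Bigr)\Bigr\rfloor\qquad(v\in C).$$
Since $d_vg_v\ge\tau$ on $C$, the level $t_v$ that corresponds to $p^i_v$ satisfies
$$\frac{i-1}\tau<t_v\le\frac i\tau .\tag{3}$$
Let $N_i$ be the total surplus of a completion of $(C,p^i)$, and let $J=\lceil m\tau\rceil+1$.

**Theorem 5.** *With $O(m)$ completions of coarse assumptions, we can find an integer $j$ such that $-J\le j<J$ and $N_j\ge0\ge N_{j+1}$. This integer satisfies*
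$$\frac{j+1}\tau\ge-(m+1)\qquad\text{and}\qquad\frac{j-1}\tau\le m.\tag{4}$$

*Proof.* Consider a completion $x$ of $(C,p^J)$. By (3), the set $A=\{v\mid t_v>m\}$ contains $C$, so $s_x(A)=N_J$. Lemma 3(1) gives $N_J<m-m\,d(A)\le0$.

In a completion of $(C,p^{-J})$, the set $A=\{v\mid t_v<-m\}$ contains $C$. Lemma 3(2) gives $N_{-J}>m\,d(A)-m\ge0$.

Binary search between $-J$ and $J$ now finds $j$ in $O(\log J)=O(m)$ steps. The bounds (4) follow from $-J\le j<J$ and $\tau\ge1$. ∎

Note that this search never solves the inside of the core. The surpluses at individual switches of $C$ may be nonzero, and only their sum is used.

## 5 Exact Assumptions

### 5.1 The Boundary of the Core

The *boundary* is the set
$$S=\{v\in C\mid g_v\le m\tau\}.$$
All weights on $S$ lie between $\tau$ and $m\tau$. So the coarse assumptions $p^i$ and $p^{i+1}$ differ on $S$ only by polynomial amounts. The next lemma shows that $S$ is nevertheless large enough to split the instance.

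**Lemma 6.** *Every edge in $\mathrm{Out}(C)$ has its source in $S$, and $S$ is splitting.*

*Proof.* Let $B$ be the set of switches from which $C$ can be reached by a path that lies entirely in $U_\tau$. Then $C\subseteq B$. No edge leads from $C$ to $B\setminus C$, because its target would belong to the component $C$. Hence $\mathrm{Out}(C)\subseteq\mathrm{Out}(B)$.

Every $e\in\mathrm{In}(B)$ has $g_e<\tau$, since otherwise its source would belong to $B$. There are at most $m-d(B)$ such edges. By (2) and $\tau\ge1$,
$$\sum_{e\in\mathrm{Out}(B)}g_e=d(B)+\sum_{e\in\mathrm{In}(B)}g_e\le m\tau .$$
All weights are positive, so $g_e\le m\tau$ for every $e\in\mathrm{Out}(C)$. This proves the first claim.

It follows that no edge leads from $C\setminus S$ to $U\setminus C$. So every component of $U\setminus S$ lies in $U\setminus C$ or in $C\setminus S$. In the first case it has fewer than $|U|/2$ switches. In the second case all its weights exceed $\tau$, and it has at most $|U|/2$ switches by the maximality of $\tau$. ∎

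### 5.2 Computing Exact Assumptions

Let $j$ be the integer from Theorem 5, and put
$$M=m(m+2),\qquad R=nM+2 .$$
For $v\in S$, we define a lower bound $\ell_v=p^{\,j-R}_v$ and an upper bound $r_v=p^{\,j+1+R}_v$. The following procedure searches between these bounds.

1. *Initialization.* Set $q=\ell$.
2. *Iteration.* Compute a completion $x$ of $(S,q)$. If some $v\in S$ has $s_x(v)>0$ and $q_v<r_v$, increase $q_v$ by one for one such $v$ and repeat this step. Otherwise, return $x$.

**Lemma 7.** *The procedure computes $O(nm^4)$ completions. The vector $x$ that it returns has zero surplus outside $S$. For $v\in S$, if $s_x(v)>0$ then $x_v=r_v$, and if $s_x(v)<0$ then $x_v=\ell_v$.*

*Proof.* For $v\in S$ we have $g_v/\tau\le m$, and therefore $r_v-\ell_v\le d_v\,m(2R+1)+1$. So there are at most $m^2(2R+1)+n=O(nm^4)$ increments.

The surplus outside $S$ is zero because $x$ is a completion. The claim on positive surpluses is the stopping condition.

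For negative surpluses, we show the invariant that $q_v>\ell_v$ implies $s_x(v)\ge0$. It holds initially. By Lemma 2(2), increasing $q_v$ by one does not decrease the surplus of any other switch. It decreases the surplus of $v$ by at most one, and that surplus was a positive integer. So the invariant is preserved. ∎

It remains to show that the bounds leave no surplus behind. A switch with positive surplus would be stuck at its upper bound. Lemma 3 would then force the whole core above the coarse assumption $p^{j+1}$, where the total surplus cannot be positive. The lower bound is handled in the same way.

**Theorem 8.** *The vector $x$ returned by the procedure is a switching flow of $(U,b)$.*

*Proof.* Since $S\subseteq C$, the vector $x$ is a completion of its own restriction to $C$. By Lemma 7 and (3), a switch with positive surplus has level greater than $(j+R)/\tau$. A switch with negative surplus has level at most $(j-R)/\tau$.

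*No surplus is positive.* Suppose that $s_x(v_0)>0$, and put $\theta^+=(j+1)/\tau$. For $\theta\ge\theta^+$, the set $A=\{v\mid t_v>\theta\}$ contains no switch with negative surplus, so $s_x(A)\ge0$. By (4), we also have $-\theta\,d(A)\le(m+1)m$. Lemma 3(1) gives
$$(t_e-\theta)\,g_e\le M\qquad\text{for all }e\in\mathrm{Out}(A).\tag{5}$$

Let $v_0,v_1,\dots,v_k$ be a simple path in $C$, so that $k\le n-1$. We show by induction on $i$ that
$$t_{v_i}>\theta^++(n-i)\,M/\tau .$$
For $i=0$ this follows from $t_{v_0}>(j+R)/\tau$. For the inductive step, put $\theta=\theta^++(n-i-1)M/\tau$, and suppose that $t_{v_{i+1}}\le\theta$. Then the edge $e$ from $v_i$ to $v_{i+1}$ lies in $\mathrm{Out}(A)$. It has $t_e-\theta>M/\tau$ and $g_e\ge\tau$, which contradicts (5).

The core is strongly connected, so all its switches have level greater than $\theta^+$. This has two consequences. First, no switch has negative surplus, and therefore $N(x)>0$. Second, $x\ge p^{j+1}$ on $C$ by (3), and therefore $N(x)\le N_{j+1}\le0$ by Lemma 2(1). This is a contradiction.

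*No surplus is negative.* Suppose that $s_x(v_0)<0$. As no surplus is positive, we have $N(x)<0$, and $s_x(A)\le0$ for all $A\subseteq U$. Put $\theta^-=(j-1)/\tau$. For $\theta\le\theta^-$ and $A=\{v\mid t_v<\theta\}$, Lemma 3(2) and (4) give
$$(\theta-t_e)\,g_e\le m+m^2\le M\qquad\text{for all }e\in\mathrm{Out}(A).\tag{6}$$

Along a simple path $v_0,\dots,v_k$ in $C$, we now have
$$t_{v_i}<\theta^--(n-i)\,M/\tau .$$
For $i=0$ this follows from $t_{v_0}\le(j-R)/\tau$. If it held for $i$ and failed for $i+1$, the edge from $v_i$ to $v_{i+1}$ would violate (6) for $\theta=\theta^--(n-i-1)M/\tau$.

Hence all switches of $C$ have level less than $\theta^-$. By (3), we get $x\le p^j$ on $C$. Lemma 2(1) gives $N(x)\ge N_j\ge0$, which is again a contradiction. ∎

## 6 Combining Coarse and Exact Assumptions

We solve an instance $(U,b)$ with $U\neq\emptyset$ as follows.

1. If the empty set is splitting, return a completion of the empty assumption.
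2. Otherwise, compute $g$, $h$, the threshold $\tau$, the core $C$, and the boundary $S$.
3. Find $j$ as in Theorem 5.
4. Run the procedure of Section 5.2 and return its result.

All completions are computed recursively, as described in Section 3.

**Theorem 9.** *Consider a terminating switch graph with $n\ge2$ switches and $m$ edges, and a supply $b$ given in binary. A switching flow, and hence the number of trains that end at each terminal, can be computed deterministically in time*
$$m^{O(\log n)}\cdot\bigl(\log(\|b\|+2)\bigr)^{O(1)}$$
*and in polynomial space. In particular, ARRIVAL can be decided in time $2^{O(\log^2 n)}$.*

*Proof.* We argue correctness by induction on $|U|$. The algorithm completes assumptions only on splitting sets, namely $\emptyset$ in Step 1, $C$ in Step 3, and $S$ in Step 4 (Lemma 6). So every recursive call has at most $|U|/2$ switches. For $|U|=1$ we have $S=C=U$, and there is no recursive call. By induction, all required completions exist and are computed correctly. By Theorem 8, the result is a switching flow. By Theorem 1, it sends the same number of trains to each terminal as every run does.

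By Theorem 5 and Lemma 7, one call computes $O(nm^4)$ completions. It therefore makes $O(n^2m^4)$ recursive calls. The recursion has at most $\lfloor\log_2n\rfloor+1$ layers, so the total number of calls is $m^{O(\log n)}$.

It remains to bound the numbers involved. Consider a call with supply $c$. All entries of its assumptions lie between the corresponding entries of $p^{-J-R}$ and $p^{J+R}$. By the bounds on $g$ and $h$, their absolute values are at most $(\|c\|+1)2^{O(m)}$. A completion solves at most $n$ components in sequence. By Corollary 4, each of them increases the bit length of the remaining supplies by $O(m)$. So one layer of recursion adds $O(nm)$ bits, and all supplies and flows have $O(\log(\|b\|+2)+nm\log n)$ bits.

Apart from its recursive calls, each call thus takes polynomial time and space. Only one call per layer is active at any time, which gives the space bound. For ARRIVAL we have $m=2n$ and $\|b\|\le1$. ∎

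The switching flow that we compute need not be the one produced by the run. The latter can be recovered as well.

**Corollary 10.** *Within the bounds of Theorem 9, we can compute how often a run departs from each switch, and hence the length of the run.*

*Proof.* Let $U$ be the set of all switches, let $x^*$ be the departure counts of a run, and fix $v\in U$. Let $\nu(k)$ be the total surplus of a completion of $(\{v\},k)$. We can compute $\nu(k)$ by solving an instance on $U\setminus\{v\}$. By Lemma 2, the function $\nu$ is nonincreasing, and $\nu(x^*_v)=0$.

Let $0\le k<x^*_v$. Interrupt the run just before the $(k+1)$-st departure from $v$, and from then on move only trains that are not at $v$. This process ends, because the graph remains terminating when $v$ becomes a terminal. Its departure counts form a completion of $(\{v\},k)$, and at least one train is waiting at $v$. So $\nu(k)>0$.

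Hence $x^*_v$ is the least $k\ge0$ with $\nu(k)\le0$. Binary search finds it within the range given by Corollary 4. ∎

Finally, we return to the parity objectives of [3]. Consider a switch graph without terminals, with one train and a priority on every vertex. The run satisfies the parity objective if the least priority that it visits infinitely often is even.

**Corollary 11.** *Whether the run satisfies a parity objective can be decided in time $m^{O(\log m)}$.*

*Proof.* By fairness, the vertices that are visited infinitely often form a strongly connected set that no edge leaves, that is, a bottom component. Turn all vertices of bottom components into terminals. The resulting graph is terminating, and Theorem 9 determines which component the train enters. The least priority in that component gives the answer. ∎
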